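\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\Mb}{\dot M^{s,p}_{\mathrm{ball}}}
\newcommand{\Db}{\mathcal D^{s}_{\mathrm{ball}}}
\newcommand{\Ds}{\mathcal D^{s}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Capa}{Cap}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Characterizations of Haj\l asz-Sobolev Extension Domains}
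\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract}\quad
For all $n\ge2$, $s\in(0,1]$ and $p\in(1,\infty)$, we prove that a bounded domain of $\R^n$ is an
$\Mb$-extension domain if and only if it satisfies an isocapacitary inequality and the places where
it locally splits into weakly connected parts have Assouad-type dimension less than $n-sp$.
No a priori assumption is made on the domain, and $s=1$ is the case of $W^{1,p}$.
For $p>n/s$, extension is equivalent to imbedding and to an averaged cigar condition, without the
slice property. For $p<n/s$, the criterion is purely geometric on Gromov hyperbolic domains, in
particular on finitely connected planar domains. We also show that the weak cigar condition is not
self-improving, which answers a question of Shvartsman.

\medskip
\noindent{\it Mathematics Subject Classification:} 46E35

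\noindent{\it Key words and phrases:} Haj\l asz-Sobolev space, extension domain, Triebel-Lizorkin
space, capacity, John domain, weak cigar domain
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Let $n\ge2$, $s\in(0,1]$ and $p\in(1,\infty)$. For an open set $U\subset\R^n$, write
$d_U(x)\equiv\dist(x,\R^n\setminus U)$. Given a measurable function $u$ on $U$, let $\Ds(u,U)$
consist of the measurable $g\ge0$ such that
\begin{equation}\label{e1.1}
|u(x)-u(y)|\le|x-y|^s[g(x)+g(y)]
\end{equation}
for all $x,y\in U$ outside a null set. The class $\Db(u,U)$ is defined in the same way, except that
\eqref{e1.1} is required only when $|x-y|<d_U(x)/2$.

\begin{defn}\label{d1.1}
The spaces $\dot M^{s,p}(U)$ and $\Mb(U)$ are defined by the finiteness of the seminorms
\[
\|u\|_{\dot M^{s,p}(U)}\equiv\inf_{g\in\Ds(u,U)}\|g\|_{L^p(U)}
\quad\text{and}\quad
[u]_U\equiv\inf_{g\in\Db(u,U)}\|g\|_{L^p(U)},
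\]
respectively. A domain $\Om$ is an \emph{$\Mb$-extension domain} if each $u\in\Mb(\Om)$ has an
extension $\widetilde u$ to $\R^n$ with $[\widetilde u]_{\R^n}\le C[u]_\Om$. For $p>n/s$, it is an
\emph{$\Mb$-imbedding domain} if each $u\in\Mb(\Om)$ satisfies, for $x,y\in\Om$ outside a null set,
\begin{equation}\label{e1.2}
|u(x)-u(y)|\le C|x-y|^{s-n/p}[u]_\Om .
\end{equation}
\end{defn}

One has $\dot M^{1,p}_{\mathrm{ball}}(U)=\dot W^{1,p}(U)$ by \cite{h96,ks08}, and
$\Mb(\R^n)=\dot F^s_{p,\infty}(\R^n)$ for $s<1$ by \cite{y03}. Thus $s=1$ gives the classical
Sobolev extension problem, while for $s<1$ the extension property means that
$\dot F^s_{p,\infty}(\R^n)|_\Om=\Mb(\Om)$. Regular, John, weak cigar and Gromov hyperbolic domains
are defined in Section \ref{s2}.

Bounded simply connected planar $W^{1,p}$-extension domains are understood; see Jones \cite{j81}
for $p=2$, Buckley and Koskela \cite{bk96} and Shvartsman \cite{s10} for $p>2$, and Koskela, Rajala
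and Zhang \cite{krz} for $1<p<2$. For general domains, the $W^{1,p}$-extension property is equivalent
to regularity together with $W^{1,p}(\Om)=M^{1,p}(\Om)$ \cite{hkt08,hkt08b}, or together with a
Bourgain-Brezis-Mironescu inequality \cite{mm26}. Regularity and a local $p$-Poincar\'e inequality
are sufficient, and for $p\ge n$ they are also necessary; see \cite{bs07,giz} and the account in
\cite{gr26}. For $p<n$ the Poincar\'e inequality is not necessary, because the boundary may have
two-sided points. Necessary conditions in this range, including bounds for the Hausdorff dimension of
the set of such points, are due to Garc\'ia-Bravo, Rajala and Takanen \cite{grt21,grt22}.

The closest earlier work is that of Zhou \cite{z11}, which treats $s\in(0,1]$ and $p\ge n/s$. Let
$p>n/s$ and $\alpha=(sp-n)/(p-1)$. By \cite[Theorem 1.2]{z11}, bounded weak $\alpha$-cigar domains
are $\Mb$-extension domains, and the converse holds under the slice property of \cite{bk96}. For
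$p=n/s$, Zhou showed that linear local connectivity is necessary. This characterizes the extension
domains for $p\ge n/s$ among the bounded quasiconformal images of uniform domains.

In this paper we remove both the restriction $p\ge n/s$ and the a priori assumptions on the domain.
From now on $\Om\subset\R^n$ is a bounded domain, $D\equiv\diam\Om$, $d\equiv d_\Om$ and
$\Om(x,r)\equiv\Om\cap B(x,r)$. We write $\cN(X,t)$ for the least number of balls of radius $t$ needed
to cover a set $X$.

\begin{defn}\label{d1.2}
For disjoint measurable subsets $E,F$ of an open set $U$, put
\[
\Capa(E,F,U)\equiv\inf\{[u]_U^p:\ u=1\text{ on }E,\ u=0\text{ on }F\}.
\]
For $0<t<r$ and $\eta>0$, the \emph{splitting set} $S_\eta(t,r)$ consists of those $x\in\Om$ for which
there are disjoint measurable $E,F\subset\Om(x,t)$ with
\begin{equation}\label{e1.3}
\Capa(E,F,\Om(x,r))<\eta\,r^{-sp}\min\{|E|,|F|\}.
\end{equation}
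The set $S_0(t,r)$ consists of those $x\in\Om$ for which $B(x,t)$ meets at least two components of
$\Om(x,r)$.
\end{defn}

The characteristic function of a component has seminorm zero, so $S_0(t,r)\subset S_\eta(t,r)$ for
every $\eta>0$. Our main result is the following.

\begin{thm}\label{t1.1}
Let $s\in(0,1]$ and $p\in(1,\infty)$. A bounded domain $\Om\subset\R^n$ is an $\Mb$-extension domain
if and only if the following two conditions hold.

{\rm(A)} There is $c>0$ such that, for all disjoint measurable $E,F\subset\Om$ with
$0<|\Om\setminus F|\le|\Om|/2$,
\[
\Capa(E,F,\Om)\ge c\,|E|\,|\Om\setminus F|^{-sp/n}.
\]

{\rm(B)} There are $\beta<n-sp$ and $C>0$ such that for every $\delta\in(0,1)$ there is $\eta>0$ with
\begin{equation}\label{e1.4}
\cN\big(S_\eta(\delta r,r)\cap B(z,r),\,\delta r\big)\le C\delta^{-\beta}
\qquad\text{for all }z\in\R^n,\ 0<r\le D.
\end{equation}
\end{thm}

For $p<n/s$, condition (A) follows from the Sobolev-Poincar\'e inequality, so (B) is exactly what must
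be added to the Sobolev imbedding to obtain extension. For $p\ge n/s$, the exponent $\beta$ is negative,
and (B) says that $S_\eta(\delta r,r)$ is empty for some fixed $\delta,\eta$ and all $r\le D$. To our
knowledge, Theorem \ref{t1.1} is new also for $W^{1,p}$ with $1<p<n$. It is proved in Section \ref{s3}.

The capacities can be eliminated in two cases. The first is $p>n/s$, for every bounded domain. Let
$\cW(\Om)$ be the Whitney decomposition of $\Om$, and let $\ell(Q)$ be the side length of a cube $Q$.

\begin{thm}\label{t1.2}
Let $s\in(0,1]$, $p\in(n/s,\infty)$ and $\alpha=(sp-n)/(p-1)$. For every bounded domain
$\Om\subset\R^n$, the following are equivalent:

{\rm(i)} $\Om$ is an $\Mb$-extension domain;

{\rm(ii)} $\Om$ is an $\Mb$-imbedding domain;

{\rm(iii)} there is $C>0$ such that any $x,y\in\Om$ with $|x-y|\ge d(x)/2$ are joined in $\Om$ by
finitely many rectifiable curves $\gamma_1,\dots,\gamma_N$, not necessarily distinct, with
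\begin{equation}\label{e1.5}
\sum_{Q\in\cW(\Om)}\ell(Q)^\alpha
\left(\frac{\#\{i:\ \gamma_i\cap Q\ne\emptyset\}}{N}\right)^{p/(p-1)}\le C|x-y|^\alpha .
\end{equation}
\end{thm}

The weak $\alpha$-cigar condition gives (iii) with $N=1$. Thus Theorem \ref{t1.2} widens the sufficient
condition of \cite[Theorem 1.2]{z11} to one that is also necessary, with no slice property. For $s=1$
the equivalence of (i) and (ii) is known; see \cite{k98,hkt08,giz}. For $s<1$,
\cite[Theorem 4.2]{z11} derives extension from (ii) only at larger exponents.

The second case is $p<n/s$, for Gromov hyperbolic domains. These include the quasiconformal images of
uniform domains, and hence all bounded finitely connected planar domains.

\begin{thm}\label{t1.3}
Let $s\in(0,1]$ and $p\in(1,n/s)$. A bounded Gromov hyperbolic domain $\Om\subset\R^n$ is an
$\Mb$-extension domain if and only if it is a John domain and there are $\beta<n-sp$ and $C>0$ with
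\begin{equation}\label{e1.6}
\cN\big(S_0(t,r)\cap B(z,r),\,t\big)\le C(r/t)^{\beta}
\qquad\text{for all }z\in\R^n,\ 0<t<r\le D.
\end{equation}
\end{thm}

For example, the best exponent for the slit disk is $\beta=1$, so it is an $\Mb$-extension domain
exactly when $sp<1$. Combining Theorem \ref{t1.3} with \cite[Corollaries 1.1 and 1.2]{z11}, which give
cases (i) and (ii) below, we cover all $p\in(1,\infty)$ for the domains considered there.

\begin{cor}\label{c1.1}
Let $\Om\subset\R^n$ be a bounded quasiconformal image of a uniform domain, $s\in(0,1)$ and
$p\in(1,\infty)$. Then $\dot F^s_{p,\infty}(\R^n)|_\Om=\Mb(\Om)$ if and only if one of the following holds:

{\rm(i)} $sp>n$ and $\Om$ is a weak $\frac{sp-n}{p-1}$-cigar domain;

{\rm(ii)} $sp=n$ and $\Om$ is a uniform domain;

{\rm(iii)} $sp<n$ and $\Om$ is a John domain satisfying \eqref{e1.6} for some $\beta<n-sp$.

\noindent For $1<sp<n$, this happens if and only if $\Om$ is a $\dot W^{1,sp}$-extension domain.
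\end{cor}

Finally, Shvartsman \cite[Section 1]{s10} asked whether a weak $\alpha$-cigar domain must be a weak
$\tau$-cigar domain for some $\tau<\alpha$. Zhou \cite[Theorem 1.3]{z11} proved this under the slice
property, together with the resulting improvement of the extension exponents. Both conclusions fail
in general.

\begin{thm}\label{t1.4}
For every $\alpha\in(0,1)$ there is a bounded weak $\alpha$-cigar domain $\Om\subset\R^2$ that is not an
$\Mb$-imbedding domain for any $s\in(0,1]$ and $p\in(2/s,\infty)$ with $(sp-2)/(p-1)<\alpha$. In
particular, $\Om$ is not a weak $\tau$-cigar domain for any $\tau\in(0,\alpha)$.
\end{thm}

Theorems \ref{t1.2} and \ref{t1.3} are proved in Section \ref{s4}, and Theorem \ref{t1.4} in Section
\ref{s5}. We do not treat $p\le1$ or unbounded domains.

\section{Preliminaries}\label{s2}

We collect here the classes of domains and the facts about Haj\l asz gradients that will be used.
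For a curve $\gamma$, we write $\ell(\gamma)$ for its length and $\gamma_{yw}$ for its subcurve from $y$
to $w$.

\begin{defn}\label{d2.1}
(i) $\Om$ is \emph{regular} if $|\Om(x,r)|\ge cr^n$ for some $c>0$, all $x\in\Om$ and all $0<r\le D$.

(ii) $\Om$ is a \emph{John domain} if there are $x_0\in\Om$ and $A\ge1$ such that each $y\in\Om$ is
joined to $x_0$ by a curve $\gamma\subset\Om$ with $\ell(\gamma_{yw})\le Ad(w)$ for all $w\in\gamma$.

(iii) $\Om$ is a \emph{weak $\alpha$-cigar domain} if there is $C>0$ such that any $x,y\in\Om$ are joined
by a rectifiable curve $\gamma\subset\Om$ with $\int_\gamma d(z)^{\alpha-1}|dz|\le C|x-y|^\alpha$.

(iv) $\Om$ is \emph{Gromov hyperbolic} if it is a Gromov hyperbolic space in the quasihyperbolic metric
$|dz|/d(z)$.
\end{defn}

Replacing $\ell(\gamma_{yw})$ by $\diam\gamma_{yw}$ in (ii) gives the same class of domains \cite{ms79}.
We use Gromov hyperbolicity only through the following result of \cite{bhk01}; see also
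\cite{bb03}, where the converse is proved.

\begin{lem}\label{l2.1}
If $\Om$ is Gromov hyperbolic, there is $A\ge1$ with the following property. If $\gamma$ is a
quasihyperbolic geodesic and $\gamma'\subset\Om$ is a curve with the same end points, then
$\ell(\gamma)\le A\ell(\gamma')$, and $\gamma'$ meets $B(w,Ad(w))$ for every $w\in\gamma$.
\end{lem}

The next result is \cite[Lemma 4.1]{z11} and goes back to \cite{hkt08b}.

\begin{lem}\label{l2.2}
A bounded domain $\Om$ is an $\Mb$-extension domain if and only if it is regular and
$\|u\|_{\dot M^{s,p}(\Om)}\le C[u]_\Om$ for all $u\in\Mb(\Om)$.
\end{lem}

For $u\in L^1(\Om)$, $x\in\Om$ and $t>0$, set
\[
\omega_u(x,t)\equiv\frac1{t^s|\Om(x,t)|^2}\int_{\Om(x,t)}\int_{\Om(x,t)}|u(y)-u(z)|\,dy\,dz,
\qquad u^\#(x)\equiv\sup_{t>0}\omega_u(x,t).
\]
Let $\cM$ be the Hardy-Littlewood maximal operator, applied to functions extended by zero. If $\Om$ is
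regular, then
\begin{equation}\label{e2.1}
C_0u^\#\in\Ds(u,\Om),\qquad u^\#\le C\cM g\quad\text{for all }g\in\Ds(u,\Om).
\end{equation}
The first assertion follows by telescoping at Lebesgue points and the second by integrating
\eqref{e1.1}; see \cite{hk98}. Regularity also gives
\begin{equation}\label{e2.2}
\omega_u(x,t)\le C\omega_u(y,2t)\le Cu^\#(y)\qquad\text{for all }y\in\Om(x,t).
\end{equation}

We often use that $[u]_V\le[u]_U$ for open $V\subset U$, and that $[\Phi(u)]_U\le L[u]_U$ if $\Phi$ is
$L$-Lipschitz. In particular, test functions for the capacity may be taken with values in $[0,1]$, and
\begin{equation}\label{e2.3}
\Capa(E,F,U)\le\lambda^{-p}[u]_U^p\qquad\text{if }u\ge m+\lambda\text{ on }E\text{ and }u\le m\text{ on }F.
\end{equation}

\begin{lem}\label{l2.3}
Let $x\in\R^n$ and let $u$ be measurable on $U=\Om(x,r)$. Let $\varphi:\R^n\to[0,1]$ be $L$-Lipschitz and
vanish outside a ball $B\subset B(x,r/5)$. Then $\varphi u$, extended by zero, satisfies
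\[
[\varphi u]_\Om\le[u]_U+L^s\|u\|_{L^p(\Om\cap B)}.
\]
\end{lem}

\begin{proof}
Let $g\in\Db(u,U)$. We check that $(g+L^s|u|)\chi_B\in\Db(\varphi u,\Om)$. Note that
$|\varphi(y)-\varphi(z)|\le L^s|y-z|^s$. This settles the pairs $y,z$ of which at most one lies in $B$. If
$y,z\in\Om\cap B$ and $|y-z|<d(y)/2$, then also $|y-z|<d_U(y)/2$, and we use
$|\varphi u(y)-\varphi u(z)|\le|u(y)-u(z)|+|u(z)||\varphi(y)-\varphi(z)|$.
\end{proof}

\begin{lem}\label{l2.4}
Let $x\in\Om$ and let $\rho\ge0$ be a locally bounded Borel function on $\Om$. Put
$u(z)\equiv\inf_\gamma\int_\gamma\rho$, where $\gamma\subset\Om$ runs over the rectifiable curves from $x$
to $z$. Then $u$ is continuous, and
\[
\widehat\rho(z)\equiv d(z)^{1-s}\sup_{B(z,d(z)/2)}\rho
\]
belongs to $\Db(u,\Om)$.
\end{lem}

\begin{proof}
The function $\widehat\rho$ is lower semicontinuous. If $|z-w|<d(z)/2$, integration over the segment
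$[z,w]$ gives $|u(z)-u(w)|\le|z-w|^s\widehat\rho(z)$.
\end{proof}

We end with conventions. For a bounded open set $U$, the family $\cW(U)$ is a decomposition of $U$ into
closed dyadic cubes with disjoint interiors such that
$100\diam Q\le\dist(Q,\partial U)\le400\diam Q$. The cubes $2Q$ have bounded overlap. The mean of $u$
over a set $V$ is $u_V$. Positive constants $C$ and $c$, and those implicit in $\ls$ and $\gs$, may depend
on $n,s,p$ and $\Om$. Dependence on further parameters is shown by subscripts, as in $C_\delta$.

\section{Proof of Theorem \ref{t1.1}}\label{s3}

We first reduce the extension property to a weak type estimate. The averaging of truncations in the
proof is an idea of Keith and Zhong \cite{kz08}; see also \cite{klvz}. Here it is applied globally,
since no local Poincar\'e inequality is available.

\begin{prop}\label{p3.1}
Let $\Om$ be regular. Suppose that, for all bounded $u\in\Mb(\Om)$ and all $\lambda>0$,
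\begin{equation}\label{e3.1}
\lambda^p|\{u^\#>\lambda\}|\le C[u]_\Om^p .
\end{equation}
Then $\Om$ is an $\Mb$-extension domain.
\end{prop}

\begin{proof}
It suffices to show that $\|u^\#\|_{L^p(\Om)}\ls[u]_\Om$ for bounded $u$. Indeed, if $u$ is unbounded, the
sharp maximal functions of its truncations at $\pm N$ increase with $N$, and by \eqref{e2.1} a fixed
multiple of their limit lies in $\Ds(u,\Om)$. So Lemma \ref{l2.2} applies.

Let $u$ be bounded, $g\in\Db(u,\Om)\cap L^p(\Om)$ and $f\equiv C_0u^\#$. We ignore the exceptional null
sets of $f$ and $g$. For $j\in\Z$, put $U_j\equiv\{f>2^j\}$ and $a_j\equiv2^{jp}|U_j|$. The sequence
$(a_j)$ is bounded by \eqref{e3.1}. On $\Om\setminus U_j$, the function $u$ is $s$-H\"older with constant
$2^{j+1}$. Let $u_j$ be a McShane extension of this restriction to $\Om$ with the same constant
($u_j=0$ if there is nothing to extend). Since $u-u_j$ vanishes off $U_j$, we have
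\begin{equation}\label{e3.2}
4f\chi_{U_j}\in\Ds(u-u_j,\Om).
\end{equation}

Let $K$ be a large integer. For $k\in\Z$, write $u=v+h+w$, where
\[
v\equiv\frac1K\sum_{j=K+1}^{2K}u_{k-j},\qquad
h\equiv\frac1K\sum_{j=K+1}^{2K}(u_{k+j}-u_{k-j}),\qquad
w\equiv\frac1K\sum_{j=K+1}^{2K}(u-u_{k+j}).
\]
We have $v^\#\le2^{k-K+1}$. So, for $K$ large,
\begin{equation}\label{e3.3}
U_k\subset\{C_0h^\#>2^k/3\}\cup\{C_0w^\#>2^k/3\}.
\end{equation}
By \eqref{e3.2}, \eqref{e2.1} and the weak type $(1,1)$ of $\cM$,
\begin{equation}\label{e3.4}
2^{kp}|\{C_0w^\#>2^k/3\}|\ls2^{k(p-1)}\int_{U_{k+K}}f\ls\sum_{j\ge K}2^{-j(p-1)}a_{k+j}.
\end{equation}

To treat $h$, put $G_k\equiv\{g>K^{-1}2^{k-2K}\}$. We claim that
\begin{equation}\label{e3.5}
2^{k+2K+2}\chi_{G_k}+\frac6K\sum_{|j|\le2K}2^{k+j}\chi_{U_{k+j}}\in\Db(h,\Om).
\end{equation}
Let $|x-y|<d(x)/2$. If $x$ or $y$ lies in $G_k$, we use that $h$ is $s$-H\"older with constant
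$2^{k+2K+2}$. If neither lies in $U_{k-2K}$, then $h(x)=h(y)=0$. In the remaining case, for each $i$,
\[
\frac{|u_i(x)-u_i(y)|}{|x-y|^s}\le2^{i+1}[\chi_{U_i}(x)+\chi_{U_i}(y)]+2K^{-1}2^{k-2K},
\]
because $u_i=u$ off $U_i$ and $x,y\notin G_k$. Sum over the $2K$ indices $i$ occurring in $h$ and divide
by $K$. Since $x$ or $y$ lies in $U_{k-2K}$, this proves \eqref{e3.5}.

At each point, the sum in \eqref{e3.5} is at most twice its largest term. Hence
\[
[h]_\Om^p\le C_K2^{kp}|G_k|+CK^{-p}\sum_{|j|\le2K}a_{k+j}.
\]
Apply \eqref{e3.1} to $h$ and use \eqref{e3.3} and \eqref{e3.4}. This gives
\[
a_k\le C_K2^{kp}|G_k|+\sum_{j\in\Z}\theta_ja_{k+j}\qquad(k\in\Z),
\]
where $\theta_j\ge0$ and $\sum_j\theta_j\le C(K^{1-p}+2^{-K(p-1)})$. As $p>1$, we can fix $K$ so that
$\sum_j\theta_j\le1/2$. The positive operator $(a_k)\mapsto(\sum_j\theta_ja_{k+j})$ then has norm at most
$1/2$ on both $\ell^\infty(\Z)$ and $\ell^1(\Z)$. Since $(a_k)$ is bounded, iteration yields
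\[
\|f\|_{L^p(\Om)}^p\ls\sum_ka_k\le2C_K\sum_k2^{kp}|G_k|\ls\|g\|_{L^p(\Om)}^p.
\]
This proves Proposition \ref{p3.1}.
\end{proof}

The next lemma says that, under (A), a weakly connected part of $\Om$ cannot be small. Its proof is a
De Giorgi iteration.

\begin{lem}\label{l3.1}
Assume {\rm(A)}. There is $c_0>0$ with the following property. Let $x\in\Om$, $0<r\le D$ and
$E\subset\Om(x,r/10)$ with $|E|>0$. If $u\ge1$ on $E$ and $[u]_{\Om(x,r)}^p\le r^{-sp}|E|$, then
\[
|\{y\in\Om(x,r):\ u(y)>3/4\}|\ge c_0r^n.
\]
In particular, taking $u\equiv1$, the domain $\Om$ is regular.
\end{lem}

\begin{proof}
For $j\ge0$, put $r_j\equiv(1+2^{-j})r/10$, $b_j\equiv1-2^{-j-2}$ and
$E_j\equiv\{y\in\Om(x,r_j):u(y)>b_j\}$. These sets decrease and contain $E$. We may assume that
$|E_0|\le|\Om|/2$. Take a $(20\cdot2^j/r)$-Lipschitz cutoff $\varphi_j$ equal to $1$ on $B(x,r_{j+1})$ and
to $0$ off $B(x,r_j)$. The function $w_j\equiv\varphi_j\min\{1,2^{j+3}(u-b_j)_+\}$ equals $1$ on
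$E_{j+1}$ and $0$ off $E_j$. By Lemma \ref{l2.3},
\[
[w_j]_\Om^p\ls2^{jp}\big([u]_{\Om(x,r)}^p+r^{-sp}|E_j|\big)\ls2^{jp}r^{-sp}|E_j|.
\]
So (A) shows that $m_j\equiv r^{-n}|E_j|$ satisfies $m_{j+1}\le C2^{jp}m_j^{1+sp/n}$. If
$Cm_0^{sp/n}\le2^{-n/s}$, then induction gives $m_j\le2^{-jn/s}m_0\to0$, contradicting $|E|>0$. Hence
$m_0\gs1$.
\end{proof}

\begin{lem}\label{l3.2}
Assume {\rm(A)}. Let $u$ be bounded, $x\in\Om$, $0<r\le D$ and $0<\delta\le1/10$. Then

{\rm(i)} $\omega_u(x,\delta r)\le C\delta^{-s}\omega_u(x,r)+C_\delta r^{-n/p}[u]_{\Om(x,r)}$;

{\rm(ii)} $\omega_u(x,\delta r)\le C_{\delta,\eta}r^{-n/p}[u]_{\Om(x,r)}$ if $\eta>0$ and
$x\notin S_\eta(\delta r,r)$;

{\rm(iii)} $\omega_u(x,t)\le C_\delta[u]_\Om$ for $t\ge\delta D$.
\end{lem}

\begin{proof}
Since $p>1$, if $|\{y\in V:|u(y)-m|\ge\lambda\}|\le(b/\lambda)^p$ for all $\lambda>\lambda_0$, then
\begin{equation}\label{e3.6}
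\frac1{|V|}\int_V|u-m|\le\lambda_0+Cb|V|^{-1/p}.
\end{equation}

For (i), let $V=\Om(x,\delta r)$, $m=u_{\Om(x,r)}$ and $\lambda_0=Cr^s\omega_u(x,r)$ with $C$ large. For
$\lambda>\lambda_0$, Chebyshev's inequality gives $|\{|u-m|>3\lambda/4\}\cap\Om(x,r)|<c_0r^n$. By Lemma
\ref{l3.1} applied to $|u-m|/\lambda$, the set $E=\{y\in V:|u(y)-m|\ge\lambda\}$ must then satisfy
$|E|\le r^{sp}\lambda^{-p}[u]_{\Om(x,r)}^p$. Now (i) follows from \eqref{e3.6} and regularity.

For (ii), let $m$ be a median of $u$ on the same set $V$. Put $E=V\cap\{u\ge m+\lambda\}$ and
$F=V\cap\{u\le m\}$, so that $|E|\le|F|$. As \eqref{e1.3} fails, \eqref{e2.3} gives
$|E|\le\eta^{-1}r^{sp}\lambda^{-p}[u]_{\Om(x,r)}^p$. The same applies to $-u$, and we use \eqref{e3.6} with
$\lambda_0=0$.

The argument for (ii), with $V=\Om$ and with (A) as the lower bound for the capacity, gives
$\int_\Om|u-m|\ls[u]_\Om$. This implies (iii).
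\end{proof}

To sum over scales, we need to know that $\partial\Om$ is porous wherever $\Om$ splits.

\begin{lem}\label{l3.3}
Assume {\rm(A)} and {\rm(B)}, and put $\delta_0\equiv1/(20\sqrt n)$. There are $\kappa,\eta_0>0$ such that,
if $0<r\le D$ and $x\in S_{\eta_0}(\delta_0r,r)$, then $B(x,r)$ meets $\partial\Om$ and contains a ball of
radius $\kappa r$ disjoint from $\partial\Om$.
\end{lem}

\begin{proof}
We take $\eta_0\le2^{-p}$. There are $E,F\subset\Om(x,\delta_0r)$ and $u:\Om(x,r)\to[0,1]$, equal to $1$ on
$E$ and to $0$ on $F$, with
\begin{equation}\label{e3.7}
[u]_{\Om(x,r)}^p<\eta_0r^{-sp}\min\{|E|,|F|\}.
\end{equation}
If $B(x,r)\subset\Om$, then \eqref{e1.1} applies to the pairs in $E\times F$. Each $g\in\Db(u,B(x,r))$ is
then at least $r^{-s}/2$ almost everywhere on $E$ or almost everywhere on $F$, contrary to \eqref{e3.7}.
So $B(x,r)$ meets $\partial\Om$. To find the ball we distinguish two cases.

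{\it Case $s<1$.} Let $r'=cr\le r/2$, where $c$ is so small that $|B(x,r')|\le|\Om|/2$, and let
$b\equiv\sup_{\Om(x,r')}d$. Take a $(2/r')$-Lipschitz cutoff $\varphi$ equal to $1$ on $B(x,r'/2)$ and to $0$
off $B(x,r')$. If $|y-z|<d(y)/2$, then $|y-z|<\min\{d(y),d(z)\}$. Hence
$(2/r')b^{1-s}\chi_{B(x,r')}\in\Db(\varphi,\Om)$. By (A) and regularity,
$r^{n-sp}\ls r^{n-p}b^{(1-s)p}$. Thus $b\gs r$, which gives the required ball inside $\Om$.

{\it Case $s=1$.} Let $Q_0\subset B(x,r/2)$ be the open cube with center $x$ and diameter $r$. Apply Lemma
\ref{l3.1} with radius $r/(2\sqrt n)$ to $u$ and to $1-u$. This gives
\begin{equation}\label{e3.8}
\int_{\Om\cap Q_0}|u-m|\gs r^n\qquad\text{for every }m\in\R.
\end{equation}
Divide $Q_0$ into $N^n$ equal open cubes, where $N\ge60$. It suffices to show that one of them misses
$\Om$ when $N$ and $\eta_0$ are suitably fixed.

Suppose instead that each such cube $Q$ contains a point $x_Q\in\Om$. Put $t\equiv3r/N$,
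$m_Q\equiv u_{\Om(x_Q,r/N)}$ and $o_Q\equiv t\,\omega_u(x_Q,t)\le1$. By regularity,
$\int_{\Om\cap Q}|u-m_Q|\ls(r/N)^no_Q$, and $|m_Q-m_{Q'}|\ls o_Q$ whenever $Q$ and $Q'$ share a face. Let
$m$ be the mean of the numbers $m_Q$. The $\ell^1$ Poincar\'e inequality on the grid $\{1,\dots,N\}^n$ gives
$\sum_Q|m_Q-m|\ls N\sum_Qo_Q$. With \eqref{e3.8}, we obtain $1\ls N^{1-n}\sum_Qo_Q$.

Let $\eta$ be given by (B) for $\delta=6/N$. At most $CN^{n-p}$ of the points $x_Q$ lie in
$S_\eta(t,r/2)$. For the others, Lemma \ref{l3.2}(ii) and \eqref{e3.7} give
$o_Q\le C_Nr^{1-n/p}[u]_{\Om(x,r)}\le C_N\eta_0^{1/p}$. Therefore
\[
1\le CN^{1-p}+C_N\eta_0^{1/p}.
\]
This is false if we first fix $N$ large and then $\eta_0$ small. Lemma \ref{l3.3} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
{\it Sufficiency.} Assume (A) and (B). By Lemma \ref{l3.1}, $\Om$ is regular, so it is enough to prove
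\eqref{e3.1}. Let $u$ be bounded and $g\in\Db(u,\Om)\cap L^p(\Om)$. Let $\delta\le\delta_0$ be a small
number to be fixed below, and let $\eta\le\eta_0$ be such that \eqref{e1.4} holds. Put $r_k\equiv2^{-k}D$
for $k\ge0$. By regularity and Lemma \ref{l3.2}(iii),
\[
u^\#(x)\le C\sup_{k\ge0}\omega_u(x,\delta r_k)+C_\delta\|g\|_{L^p(\Om)}.
\]
Note also that $r^{-n}[u]_{\Om(x,r)}^p\ls\cM(g^p)(x)$ for all $r$.

Suppose that $u^\#(x)>\lambda$, while $\|g\|^p_{L^p(\Om)}$ and $\cM(g^p)(x)$ are at most
$c_\delta\lambda^p$, with $c_\delta$ small enough. Then $\omega_u(x,\delta r_k)\gs\lambda$ for some $k$. By
Lemma \ref{l3.2}(ii) and (i), the point $x$ belongs to
\[
X_k\equiv\{y\in S_\eta(\delta r_k,r_k):\ \omega_u(y,r_k)>c\,\delta^s\lambda\},
\]
where $c$ does not depend on $\delta$.

Let $B_{k,i}$ be the balls of radius $r_k$ centered at a maximal $r_k$-separated subset of $X_k$. By
\eqref{e1.4}, the outer measure of $\bigcup_kX_k$ is at most
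$C\delta^{n-\beta}\sum_{k,i}|B_{k,i}|$. By Lemma \ref{l3.3}, each $B_{k,i}$ contains a ball of radius
$\kappa r_k/2$ on which $\kappa r_k/2\le\dist(\cdot,\partial\Om)\le2r_k$. These smaller balls have bounded
overlap, since a point lies in them for boundedly many $k$, and for boundedly many $i$ once $k$ is given.
By \eqref{e2.2}, $\Om\cap B_{k,i}\subset\{u^\#>\mu\}$, where $\mu\equiv c'\delta^s\lambda$ and
$c'\in(0,1)$ does not depend on $\delta$. The $5r$-covering lemma and regularity now give
\[
\sum_{k,i}|B_{k,i}|\ls\Big|\bigcup_{k,i}B_{k,i}\Big|\ls|\{u^\#>\mu\}|.
\]
Using the weak type $(1,1)$ of $\cM$, we conclude that
\begin{equation}\label{e3.9}
\lambda^p|\{u^\#>\lambda\}|\le C_\delta\|g\|_{L^p(\Om)}^p+C\delta^{n-sp-\beta}\mu^p|\{u^\#>\mu\}|.
\end{equation}
This also holds when $\|g\|_{L^p(\Om)}^p>c_\delta\lambda^p$, because $|\Om|<\infty$. Fix $\delta$ so that
$C\delta^{n-sp-\beta}\le1/2$. The supremum of the left side of \eqref{e3.9} over $0<\lambda\le\lambda_1$ is
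finite for each $\lambda_1$, and $\mu\le\lambda$. So the last term can be absorbed, and \eqref{e3.1} follows.

\medskip
{\it Necessity of {\rm(A)}.} Let $\Om$ be an $\Mb$-extension domain. By Lemma \ref{l2.2} it is regular. Let
$E,F$ be as in (A), $V\equiv|\Om\setminus F|$, and let $u=1$ on $E$ and $u=0$ on $F$. For $x\in E$, choose
$t\le D$ with $|\Om(x,t)|=2V$. Then
\begin{equation}\label{e3.10}
t\ls V^{1/n}\qquad\text{and}\qquad|F\cap B(x,t)|\ge V.
\end{equation}
For $g\in\Ds(u,\Om)$, averaging \eqref{e1.1} over $y\in F\cap B(x,t)$ gives $1\ls V^{s/n}\cM g(x)$ for
almost every $x\in E$. Hence $|E|\ls V^{sp/n}\|g\|_{L^p(\Om)}^p$, and Lemma \ref{l2.2} yields (A).

\medskip
{\it Necessity of {\rm(B)}.} By Lemma \ref{l2.2} and \eqref{e2.1},
\begin{equation}\label{e3.11}
\|v^\#\|_{L^p(\Om)}\ls[v]_\Om
\end{equation}
for bounded $v$, which we may allow to be complex valued. Fix $r\le D$ and a half-open cube $P_0$ with
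center $z$ and side $\ell_0\equiv r/(1000\sqrt n)$. Put $\ell_j\equiv2^{-j}\ell_0$. Since \eqref{e1.4} is
trivial for $\delta$ bounded below, we may assume that $\delta r\le\ell_K<2\delta r$ for some integer
$K\ge0$. For $0\le j\le K$, let $\cT_j$ be the family of dyadic subcubes of $P_0$ of side $\ell_j$ that meet
$S_\eta(\delta r,r)$. We claim that, if $\eta=\eta(\delta)\le1$ is small enough, then
\begin{equation}\label{e3.12}
\sum_{j=k}^K\ \sum_{P'\in\cT_j,\ P'\subset P}\ell_j^{\,n-sp}\le C_1\ell_k^{\,n-sp}
\qquad\text{for all }P\in\cT_k,\ 0\le k\le K,
\end{equation}
with $C_1>1$ independent of $\delta$, $r$ and $P_0$.

Assume this for now, and put $m_j\equiv\ell_j^{\,n-sp}\#\cT_j$. Summing over $P$ gives
$\sum_{j=k}^Km_j\le C_1m_k$, and hence $\sum_{j=k+1}^Km_j\le(1-1/C_1)\sum_{j=k}^Km_j$. Define
$\epsilon>0$ by $2^{-\epsilon}=1-1/C_1$. Then $m_K\le C_12^{-K\epsilon}m_0$, and so
$\#\cT_K\le C_12^{K(n-sp-\epsilon)}$. A ball of radius $r$ is covered by boundedly many cubes $P_0$. Thus
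(B) holds with $\beta=n-sp-\epsilon$.

To prove \eqref{e3.12}, we combine the test functions of all the splitting points. For $Q\in\cT_K$, pick
$x_Q\in Q\cap S_\eta(\delta r,r)$ and a function $u_Q:\Om(x_Q,r)\to[0,1]$ witnessing \eqref{e1.3}. Lemma
\ref{l3.1}, applied to $u_Q$ and $1-u_Q$, shows that for $10\delta r\le t\le r$,
\begin{equation}\label{e3.13}
|\{u_Q>3/4\}\cap\Om(x_Q,t)|\ge c_0t^n,\qquad|\{u_Q<1/4\}\cap\Om(x_Q,t)|\ge c_0t^n.
\end{equation}
All the $u_Q$ are defined on $U\equiv\Om(z,r/2)$. Let $\varepsilon_Q$ be independent random variables,
uniform on $\{0,1\}$, and put
\[
v\equiv\exp\Big(i\sum_{Q\in\cT_K}\varepsilon_Qu_Q\Big).
\]
Then $[v]_U\le\sum_Q[u_Q]_U\ls2^{Kn}(\eta r^{n-sp})^{1/p}$. We choose $\eta=\eta(\delta)$ so small that
$[v]_U^p\le\ell_k^{\,n-sp}$ for all $0\le k\le K$. Conditioning on all variables but $\varepsilon_Q$ and
using $|e^{ia}-1|+|e^{i(a+b)}-1|\ge|e^{ib}-1|$, we get
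\begin{equation}\label{e3.14}
\mathbb E|v(y)-v(y')|\ge\sin(1/4)\qquad\text{if }u_Q(y)>3/4\text{ and }u_Q(y')<1/4.
\end{equation}

Fix $P\in\cT_k$ with center $z_P$. Let $\varphi$ be an $\ell_k^{-1}$-Lipschitz cutoff equal to $1$ on
$B(z_P,20\sqrt n\,\ell_k)$ and to $0$ off $B(z_P,40\sqrt n\,\ell_k)\subset B(z,r/10)$. By Lemma \ref{l2.3}
and \eqref{e3.11}, the function $f\equiv\mathbb E(\varphi v)^\#$ satisfies
$\|f\|_{L^p(\Om)}^p\ls\ell_k^{\,n-sp}$.

For $P'\in\cT_j$ with $P'\subset P$, choose $Q\in\cT_K$ inside $P'$ and put $V_{P'}\equiv\Om(x_Q,10\ell_j)$.
Then $\varphi=1$ on $V_{P'}$, and \eqref{e3.13}, \eqref{e3.14} and \eqref{e2.2} show that $f\gs\ell_j^{-s}$ on
$V_{P'}$. For fixed $j$, the sets $V_{P'}$ have bounded overlap. Summing a geometric series, we obtain
\[
\sum_{j=k}^K\ \sum_{P'\in\cT_j,\ P'\subset P}\ell_j^{-sp}\chi_{V_{P'}}\ls f^p.
\]
Since $|V_{P'}|\gs\ell_j^n$, integration gives \eqref{e3.12}. The proof of Theorem \ref{t1.1} is complete.
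\end{proof}

\section{Proofs of Theorems \ref{t1.2} and \ref{t1.3}}\label{s4}

The implication (ii)$\Rightarrow$(iii) below is a discrete form of the duality between modulus and
probability measures on curves; compare \cite{ads15}.

\begin{proof}[Proof of Theorem \ref{t1.2}]
Put $p'=p/(p-1)$, so that $\alpha=(s-n/p)p'$. We use the standard Morrey inequality, obtained by
telescoping: if $g\in L^p(P)$ and \eqref{e1.1} holds on a cube $P$ outside a null set, then $u$ has a
continuous representative on $P$ with
\begin{equation}\label{e4.1}
|u(y)-u(z)|\ls|y-z|^{s-n/p}\|g\|_{L^p(P)}\qquad(y,z\in P).
\end{equation}
Applied to an extension of $u$, this gives (i)$\Rightarrow$(ii).

(ii)$\Rightarrow$(i). Let $x\in\Om$ and $r<D/2$. The function $(1-|\cdot-x|/r)_+$ has seminorm at most
$r^{-s}|\Om(x,r)|^{1/p}$ and vanishes at some point of $\Om\cap\partial B(x,r)$. So \eqref{e1.2} shows that
$\Om$ is regular. If $E,F$ are as in (A), $|E|>0$ and $V=|\Om\setminus F|$, then \eqref{e3.10} and
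\eqref{e1.2} give $\Capa(E,F,\Om)\gs V^{1-sp/n}\ge|E|V^{-sp/n}$. This is (A).

Next let $u:\Om(x,r)\to[0,1]$ equal $1$ and $0$ on two subsets of $\Om(x,\delta r)$ of positive measure,
where $\delta\le1/10$. Multiply $u$ by a cutoff equal to $1$ on $B(x,r/10)$. By Lemma \ref{l2.3} and
\eqref{e1.2},
\[
1\ls(\delta r)^{sp-n}\big([u]_{\Om(x,r)}^p+r^{n-sp}\big).
\]
For small $\delta$, this forces $[u]_{\Om(x,r)}^p\gs r^{n-sp}$. Thus $S_\eta(\delta r,r)$ is empty when
$\delta$ and $\eta$ are small. So (B) holds, and Theorem \ref{t1.1} applies.

(iii)$\Rightarrow$(ii). Let $g\in\Db(u,\Om)\cap L^p(\Om)$. Then \eqref{e4.1} holds on $2Q$ for each
$Q\in\cW(\Om)$, and we may take $u$ continuous. If $|x-y|<d(x)/2$, the segment $[x,y]$ meets boundedly many
cubes, and \eqref{e1.2} follows. Otherwise, for each $i$,
\[
|u(x)-u(y)|\ls\sum_{Q\cap\gamma_i\ne\emptyset}\ell(Q)^{s-n/p}\|g\|_{L^p(2Q)}.
\]
Averaging over $i$, and using H\"older's inequality and \eqref{e1.5}, we get \eqref{e1.2}.

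(ii)$\Rightarrow$(iii). Fix $x,y$ with $|x-y|\ge d(x)/2$. A rectifiable curve $\gamma\subset\Om$ joining
them is not contained in any $2Q$. Hence
\begin{equation}\label{e4.2}
\int_\gamma\chi_{2Q}\,|dz|\ge\ell(Q)/2\qquad\text{whenever }Q\in\cW(\Om)\text{ meets }\gamma.
\end{equation}
Consider the space of sequences $(f_Q)_{Q\in\cW(\Om)}$ with the norm
$(\sum_Q\ell(Q)^\alpha|f_Q|^{p'})^{1/p'}$. To each such $\gamma$ associate the characteristic function of
the finite set $\{Q:Q\cap\gamma\ne\emptyset\}$. Let $R$ be the distance from $0$ to the convex hull of these
sequences. Rational convex combinations are dense in this hull, so it suffices to show that
$R\ls|x-y|^{s-n/p}$.

By the Hahn-Banach theorem, there are numbers $a_Q$, which we may take nonnegative, with
\[
\sum_Q\ell(Q)^{n-sp}a_Q^p\le1\qquad\text{and}\qquad\sum_{Q\cap\gamma\ne\emptyset}a_Q\ge R
\quad\text{for every }\gamma.
\]
Apply Lemma \ref{l2.4} to $\rho\equiv\sum_Qa_Q\ell(Q)^{-1}\chi_{2Q}$. Then $u(x)=0$, and $u(y)\ge R/2$ by
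\eqref{e4.2}. The ball $B(z,d(z)/2)$ meets boundedly many cubes $2Q$. Each of them has $\ell(Q)$ comparable
to $d(z)$ and $\dist(z,Q)\ls\ell(Q)$. Thus
$[u]_\Om^p\le\int_\Om\widehat\rho^{\,p}\ls\sum_Q\ell(Q)^{n-sp}a_Q^p\le1$. Now \eqref{e1.2} gives the bound
for $R$, and Theorem \ref{t1.2} is proved.
\end{proof}

By \eqref{e4.2}, $\sum_{Q\cap\gamma\ne\emptyset}\ell(Q)^\alpha\ls\int_\gamma d(z)^{\alpha-1}|dz|$. So a weak
$\alpha$-cigar domain satisfies (iii) with $N=1$, as stated in the introduction.

For Theorem \ref{t1.3} we need the usual chaining estimate. Write
$I_Ug(y)\equiv\int_Ug(\xi)|y-\xi|^{s-n}\,d\xi$.

\begin{lem}\label{l4.1}
Let $U$ be a bounded open set, $g\in\Db(u,U)\cap L^p(U)$, and let $y\in U$ be a Lebesgue point of $u$.
Suppose that a curve $\gamma\subset U$ joins $y$ to a cube $Q\in\cW(U)$, and that
$|y-\xi|\le Ad_U(\xi)$ for all $\xi\in\gamma$. Then $|u(y)-u_Q|\le C_AI_Ug(y)$.
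\end{lem}

\begin{proof}
Join $Q$ to a Whitney cube containing $y$ by a chain of distinct, successively touching Whitney cubes that
meet $\gamma$. Continue the chain by dyadic subcubes shrinking to $y$. Consecutive cubes $P,P'$ have
comparable sizes, and \eqref{e1.1} gives $|u_P-u_{P'}|\ls\ell(P)^{s-n}\int_{P\cup P'}g$. Every cube $P$ of the
chain lies in $B(y,C_A\ell(P))$, and there are boundedly many of each size. Hence
$\sum_P\ell(P)^{s-n}\chi_P(\xi)\le C_A|y-\xi|^{s-n}$. Summation proves the lemma.
\end{proof}

Step 2 of the next proof follows the method of Buckley and Koskela \cite{bk95}, which Zhou
\cite{z11b} adapted to Haj\l asz-Sobolev spaces.

\begin{proof}[Proof of Theorem \ref{t1.3}]
We show that (A) holds if and only if $\Om$ is a John domain, and that in this case there are $c,\eta>0$ with
\begin{equation}\label{e4.3}
S_\eta(t,r)\subset S_0(t,cr)\qquad\text{for }0<t<cr,\ r\le D.
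\end{equation}
Since $S_0(t,r)$ lies in every splitting set with the same radii, (B) is then equivalent to \eqref{e1.6}
with some $\beta<n-sp$. So the result follows from Theorem \ref{t1.1}.

{\it Step 1. A John domain satisfies {\rm(A)}.} Let $Q_0\in\cW(\Om)$ contain $x_0$, and put
$q=np/(n-sp)$. Lemma \ref{l4.1} and the Hardy-Littlewood-Sobolev inequality give
$\|u-u_{Q_0}\|_{L^q(\Om)}\ls[u]_\Om$. For $E,F$ as in (A) we have $|E|\le|\Om\setminus F|\le|F|$. Therefore
$\Capa(E,F,\Om)\gs|E|^{1-sp/n}\ge|E||\Om\setminus F|^{-sp/n}$.

{\it Step 2. Condition {\rm(A)} implies that $\Om$ is a John domain.} We claim that every quasihyperbolic
geodesic $\gamma$, with end points $y$ and $z$, satisfies
\begin{equation}\label{e4.4}
\min\{\diam\gamma_{yw},\diam\gamma_{wz}\}\ls d(w)\qquad\text{for all }w\in\gamma.
\end{equation}
Let $b\equiv Ad(w)$, with $A$ from Lemma \ref{l2.1}. Let $y'\in\gamma_{yw}$ and $z'\in\gamma_{wz}$ be
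farthest from $w$. We may assume that both lie outside $\overline{B(w,2b)}$. By Lemma \ref{l2.1}, they
belong to different components of $\Om\setminus\overline{B(w,b)}$. One of these components, say the
component $G$ of $y'$, has $|G|\le|\Om|/2$.

The function $u\equiv\chi_G\min\{1,(|\cdot-w|-b)/b\}$ is locally $(1/b)$-Lipschitz in $\Om$ and locally
constant outside $\overline{B(w,2b)}$. If $|\xi-\xi'|<d(\xi)/2$ and $u(\xi)\ne u(\xi')$, the segment
$[\xi,\xi']$ meets $\overline{B(w,2b)}$, where $d\le3b$. Then $|\xi-\xi'|<3b$ and $\xi\in B(w,5b)$. So
$b^{-s}\chi_{B(w,5b)}\in\Db(u,\Om)$. Applying (A) to $E=G\setminus B(w,2b)$ and $F=\Om\setminus G$, we get
\[
|G|\ls b^n+b^{n-sp}|G|^{sp/n}.
\]
As $sp<n$, it follows that $|G|\ls b^n$. On the other hand, $\chi_G$ has seminorm zero on
$\Om(y',|y'-w|/2)$, so Lemma \ref{l3.1} gives $|G|\gs|y'-w|^n$. This proves \eqref{e4.4}.

Now fix $z=x_0$. If $\diam\gamma_{wx_0}\ls d(w)$, then $d(x_0)\ls d(w)$, and so $D\ls d(w)$. Thus
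\eqref{e4.4} gives $\diam\gamma_{yw}\ls d(w)$ in all cases, and $\Om$ is a John domain.

{\it Step 3. Proof of \eqref{e4.3}.} We first note that a connected set $G\subset\Om(x,b)$ has diameter at
most $Cb$ in the inner length metric of the John domain $\Om$. Indeed, follow the John curve from a point of
$G$ for length $b$, or until it ends. We arrive at $x_0$, or at a point of $B(x,2b)$ where $d\ge b/A$. Two
points of the latter kind at distance less than $b/A$ are joined by a segment in $\Om$. Hence $G$ is covered
by boundedly many open inner balls of radius $3b$, and connectedness gives the assertion.

Let $x\in\Om\setminus S_0(t,cr)$ and $U\equiv\Om(x,r)$. Any $y,z\in\Om(x,t)$ lie in one component of
$\Om(x,cr)$. If $c$ is small enough, the preceding remark and Lemma \ref{l2.1} show that a quasihyperbolic
geodesic $\gamma$ of $\Om$ from $y$ to $z$ stays in $B(x,r/2)$. Choose $w\in\gamma$ with
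$\diam\gamma_{yw}=\diam\gamma_{wz}$. Since $d_U\ge\min\{d,r/2\}$ on $\gamma$, \eqref{e4.4} allows us to apply
Lemma \ref{l4.1} in $U$ to both halves of $\gamma$, with a cube containing $w$. Thus
\[
|u(y)-u(z)|\ls I_Ug(y)+I_Ug(z)
\]
for $g\in\Db(u,U)\cap L^p(U)$ and all Lebesgue points $y,z\in\Om(x,t)$ of $u$. Suppose that $u=1$ on $E$ and
$u=0$ on $F$, where $E,F\subset\Om(x,t)$. Then $I_Ug\gs1$ almost everywhere on one of these sets. By Young's
inequality,
\[
\min\{|E|,|F|\}\ls\|I_Ug\|_{L^p(U)}^p\ls r^{sp}\|g\|_{L^p(U)}^p.
\]
So $x\notin S_\eta(t,r)$ for a fixed small $\eta$. This proves \eqref{e4.3} and Theorem \ref{t1.3}.
\end{proof}

\section{Proof of Theorem \ref{t1.4}}\label{s5}

We remove from a square a thin Cantor family of horizontal walls with staggered windows. To pass the walls,
a curve must run a distance comparable to $L_k$ in a corridor of width $h_k$, for some $k$. The parameters
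make $L_kh_k^{\alpha-1}$ small and $L_kh_k^{\tau-1}$ large for every $\tau<\alpha$.

\begin{proof}[Proof of Theorem \ref{t1.4}]
Put $h_k\equiv2^{-k^2}$ and $L_k\equiv4^{-k}h_k^{1-\alpha}$. Fix $k_0$ so large that, for all $k\ge k_0$,
\begin{equation}\label{e5.1}
100h_k\le L_k\le\frac{2^{-k}}{10},\qquad
\Big(\frac{h_{k+1}}{h_k}\Big)^\alpha\le\frac14,\qquad
\sum_{i>k}2h_i(10h_k2^i+2)\le h_k.
\end{equation}
Let $[0,h_{k_0}]$ be the only interval of generation $k_0$. Each interval $J$ of generation $k$ contains two
intervals of generation $k+1$, namely the closed intervals $J^+$ and $J^-$ of length $h_{k+1}$ at its upper
and lower ends. Let $\Lambda$ be the resulting Cantor set, which has measure zero. For $\zeta\in\Lambda$, let
$e_k(\zeta)\in\{+,-\}$ be the sign with $\zeta\in J^{e_k(\zeta)}$, where $J$ is the interval of generation
$k$ containing $\zeta$. On an interval of generation $j$, the signs $e_k$ with $k<j$ are constant. Define the
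windows
\[
W_k^+\equiv2^{-k}\Z+(-h_k,h_k),\qquad W_k^-\equiv W_k^++L_k,
\]
and put
\[
Z\equiv\big\{(t,\zeta)\in[0,1]\times\Lambda:\ t\notin W_k^{e_k(\zeta)}\text{ for all }k\ge k_0\big\},
\qquad\Om\equiv(-3,3)^2\setminus Z.
\]
The set $Z$ is compact and nowhere dense. Step 1 will show, in particular, that $\Om$ is connected.

\medskip
{\it Step 1. $\Om$ is a weak $\alpha$-cigar domain.} For every interval $I$,
\begin{equation}\label{e5.2}
\int_I\dist(t,\Lambda)^{\alpha-1}\,dt\ls|I|^\alpha.
\end{equation}
If $I$ is an interval of generation $k$, summing over its gaps bounds the integral by
$C\sum_{j\ge k}2^{j-k}h_j^\alpha\ls h_k^\alpha$. In general, take the least $k\ge k_0$ with $h_k\le|I|$. Then
$I$ meets at most three intervals of generation $k$, and the rest of $I$ consists of at most four intervals
disjoint from $\Lambda$. This gives \eqref{e5.2}.

Let $x,y\in\Om$ and $r\equiv|x-y|>0$. Since $\Om$ is dense in the square, we may assume that $r\le1/10$. If
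$\dist(x,Z)\ge1$, the two segments joining $x$ and $y$ to $(1-r/3)x$ form a suitable curve. So let
$\dist(x,Z)<1$. The curves below then stay at distance at least $1/2$ from the sides of the square. It
therefore suffices to bound the \emph{cost} $\int_\gamma\dist(z_2,\Lambda)^{\alpha-1}|dz|$ of a curve $\gamma$
avoiding $Z$. After arbitrarily small moves inside $\Om$, we may assume that $x_2,y_2\notin\Lambda$.

By \eqref{e5.2}, there is $b$ with $|b-x_2|\le r$ and $\dist(b,\Lambda)\gs r$. The polygonal path through
$x$, $(x_1,b)$, $(y_1,b)$, $y$ has cost at most $Cr^\alpha$, but it may meet $Z$. Take $k$ so large that
$x_2,y_2,b$ are at distance more than $2h_k$ from the intervals of generation $k$. Shift both vertical sides
by at most $2^{-k}$ so that their abscissas lie in $2^{-k}\Z$, and reconnect the path horizontally. The added
cost tends to $0$ as $k\to\infty$.

Suppose that a vertical side with abscissa $a$ crosses an interval $J=[m,m+h_k]$ of generation $k$. Replace
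its part between the heights $m+h_k/2$ and $m-h_k$ by the polygonal path through
\[
(a,m+h_k/2),\quad(a+L_k,m+h_k/2),\quad(a+L_k,m-h_k),\quad(a,m-h_k).
\]
Now $J^+$ is crossed in $W_k^+$ and $J^-$ in $W_k^-$. After doing this for every such $J$, the path avoids
$Z$. The cost of its vertical parts is unchanged. The new horizontal parts are at distance at least $h_k/4$
from $\R\times\Lambda$, so their total cost is at most $C2^kL_kh_k^{\alpha-1}=C2^{-k}$. For large $k$ we obtain
the required curve.

\medskip
{\it Step 2. Every crossing uses a corridor.} For $j\ge k_0$, let $A_j$ be the set of $z\in\Om$ such that
$0\le z_1\le1$, $z_2$ lies in an interval of generation $j$,
\[
\dist(z_1,2^{-j}\Z)\le L_j\qquad\text{and}\qquad d(z)\le6h_j.
\]
Call a curve in $\Om$ a \emph{$j$-crossing} if, for some interval $J$ of generation $j$, it joins the top and
bottom of $[1/4,3/4]\times J$ inside this rectangle, and its abscissas stay at distance at least $L_i/4$ from
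$W_i^{e_i}$ for all $k_0\le i<j$. Here the $e_i$ are the signs of $J$. We claim that every $k$-crossing has
length at least $L_j/4$ in $A_j$ for some $j\ge k$.

First, $d\le6h_j$ on a $j$-crossing. To see this, let $z$ be a point of it and $\zeta\in\Lambda\cap J$. The
interval $[z_1-5h_j,z_1+5h_j]$ misses $W_i^{e_i(\zeta)}$ for $i<j$. By \eqref{e5.1}, the sets
$W_i^{e_i(\zeta)}$ with $i\ge j$ cover a part of it of measure at most $3h_j$. So it contains some $t$ with
$(t,\zeta)\in Z$.

Next, if the abscissas of a $j$-crossing stay at distance at least $L_j/4$ from $W_j^+$, then it contains a
$(j+1)$-crossing over $J^+$. The same holds for $W_j^-$ and $J^-$. Starting from a $k$-crossing, this cannot
be repeated forever, since the nested compact subcurves would have a common point in $Z$. So we reach a
$j$-crossing whose abscissas come within $L_j/4$ of both $W_j^+$ and $W_j^-$. Along it,
$\dist(z_1,2^{-j}\Z)$ takes all values between $L_j/4+h_j$ and $3L_j/4-h_j$. The claim follows.

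\medskip
{\it Step 3. Failure of the imbedding.} Let $p>2/s$ and $\tau\equiv(sp-2)/(p-1)<\alpha$. For $k>k_0$, put
\[
x\equiv(1/2,2h_k),\quad y\equiv(1/2,-h_k),\quad R\equiv L_{k-1}/2,\quad
\rho\equiv R^{-1}\chi_{B(x,R)}+\sum_{j\ge k}4L_j^{-1}\chi_{A_j}.
\]
Then $x,y\in\Om$, and $\rho$ is locally bounded in $\Om$. Since $\dist(1/2,W_i^-)=L_i-h_i$ for all $i\ge k_0$,
we have $(1/2,0)\in Z$, and so $d(x)\le2h_k\le R$. For the same reason, a curve from $x$ to $y$ in
$\Om(x,R)$ contains a $k$-crossing over $[0,h_k]$, all of whose signs are minus. By Step 2,
$\int_\gamma\rho\ge1$ for every rectifiable $\gamma\subset\Om$ from $x$ to $y$. Thus the function $u$ of Lemma
\ref{l2.4} has $u(x)=0$ and $u(y)\ge1$.

The first term of $\rho$ contributes at most $CR^{-s}\chi_{B(x,3R)}$ to $\widehat\rho$. If $B(z,d(z)/2)$
meets $A_j$, then $d(z)\le12h_j$ and $\dist(z,A_j)\le6h_j$. The set $A_j$ is covered by $C4^j$ rectangles of
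size $2L_j\times h_j$. So the $L^p$ norm of the contribution of $A_j$ is at most
\[
Ch_j^{1-s}L_j^{-1}(4^jL_jh_j)^{1/p}=C4^{j/p}(L_jh_j^{\tau-1})^{-(p-1)/p}
=C4^j\,2^{-(\alpha-\tau)j^2(p-1)/p}.
\]
These numbers are summable, and hence $[u]_\Om\ls R^{2/p-s}+1$. If \eqref{e1.2} held, we would get
\[
1\ls(h_k/R)^{s-2/p}+h_k^{s-2/p}.
\]
This is false for large $k$, because $h_k/R\le h_k/h_{k-1}\to0$.

Finally, given $\tau\in(0,\alpha)$, take $s=1$ and $p=(2-\tau)/(1-\tau)$. By Theorem \ref{t1.2} and the
remark after its proof, $\Om$ is not a weak $\tau$-cigar domain. The proof of (iii)$\Rightarrow$(ii) treats
each pair of points separately, and $|x-y|=3h_k\to0$. So the version of the condition used in \cite{s10},
which concerns only nearby points, fails as well. This completes the proof of Theorem \ref{t1.4}.
\end{proof}

\end{document}
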